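\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\title[Natural boundaries for the Anderson--Bernoulli model]{The Spectrum of the Anderson--Bernoulli Model\\ as a Natural Boundary for the Averaged Resolvent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Aff}{\mathsf A}
\newcommand{\Sim}{\mathsf S}
\newcommand{\D}{\mathrm D}
\newcommand{\rad}{\mathrm r}
\newcommand{\eps}{\varepsilon}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ran}{ran}

\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
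\newtheorem{rem}{Remark}

\begin{document}

\begin{abstract}
Let $H=\Delta+V$ be the Anderson--Bernoulli operator on $\ell^2(\Z^d)$, whose potential takes the values $0$ and $\lambda$ independently with probabilities $p$ and $1-p$. We prove that, in every dimension, for every $p\in(0,1)$ and for all $\lambda$ outside a set of capacity zero, the averaged resolvent of $H$ has no meromorphic extension across any point of the spectrum. Equivalently, the integrated density of states is nowhere analytic on the spectrum, however weak the disorder. The same holds on the band attached to an atom, in generic position, of any compactly supported non-degenerate single-site law. In dimension one we also obtain the conclusion for every $\lambda\neq0$ and all $p$ outside a set of capacity zero. We show moreover that the integrated density of states is then not $C^\infty$ near any energy lying in exactly one of the two bands.
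\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Since the work of Lifshitz \cite{Lif65} and Halperin \cite{Hal67}, the regularity of the density of states has been a central question about random Schr\"odinger operators. Its strongest form asks whether the averaged resolvent can be continued analytically across the spectrum. This is possible for several very regular single-site laws: the Cauchy law \cite{Llo69}, the Gaussian law at strong disorder \cite{CFS84} and, in dimension one, laws with exponentially decaying Fourier transform \cite{CK86}. For a potential with two values, singularities spread over the spectrum are known when the coupling is strong or one of the values is rare. To our knowledge, at weak coupling and fixed weights it was not known in any dimension whether the density of states can be analytic on a subinterval of the spectrum. We show that it cannot, apart from a possible set of parameters of capacity zero.

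Let us fix the setting. The Anderson model with single-site law $\mu$ is the operator
\[
H=\Delta+V \quad\text{on } \ell^2(\Z^d),\qquad (\Delta f)(x)=\sum_{|y-x|=1}f(y),
\]
where the $V(x)$ are independent with law $\mu$. All laws in this paper have compact support. The spectrum of $H$ is almost surely the set
\[
\Sigma=\bigcup_{a\in\supp\mu}J_a,\qquad J_a=[a-2d,a+2d];
\]
see \cite{KS80}. We call $J_a$ the \emph{band} of $a$. The \emph{averaged resolvent} $G$ and the \emph{integrated density of states} $N$ are related by
\begin{equation}\label{eq:G}
G(z)=\E\inner{\delta_0}{(H-z)^{-1}\delta_0}=\int\frac{dN(E)}{E-z}\qquad(\Im z>0).
\end{equation}
A set $J\subset\R$ is a \emph{natural boundary} for $G$ if $G$ has no meromorphic extension from the upper half-plane to a neighborhood of any point of $J$. The \emph{Anderson--Bernoulli model} corresponds to $\mu=p\delta_0+(1-p)\delta_\lambda$.

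The most precise information on this model concerns $d=1$. Halperin's argument, made rigorous by Simon and Taylor \cite{ST85}, bounds the H\"older exponent of $N$ from above. For $p=1/2$ the bound is $2\log 2/\operatorname{arccosh}(1+|\lambda|/2)$, which carries no information when $|\lambda|\le 9/4$. At large coupling the measure $dN$ is not absolutely continuous \cite{CKM87,MM87}. At small coupling the known results go in the opposite direction. Away from the center and the edges of the band, the H\"older exponent tends to $1$ as $\lambda\to0$ \cite{Bou12,HV17}. Bourgain \cite{Bou14} proved that, for $p=1/2$ and suitable small algebraic couplings, $N$ has any prescribed finite number of derivatives away from the edges. The formal expansion in $\lambda$ has anomalies at the energies $2\cos\pi\alpha$ with $\alpha=1/2$ and $1/3$, and they were predicted for all rational $\alpha$ \cite{KW81,DG84}. Such anomalies concern the limit $\lambda\to0$ and do not imply a singularity at any fixed coupling.

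Our main result is Theorem \ref{thm:main}. It holds in every dimension and for every weight. It states that an atom of $\mu$ makes its whole band a natural boundary, provided that the position of the atom avoids a set of capacity zero. The Anderson--Bernoulli case is Corollary \ref{cor:bernoulli}. In dimension one the two parameters can exchange roles: Theorem \ref{thm:weights} treats every finite set of values, with the exceptional set now in the weights. Under the same hypotheses, Theorem \ref{thm:smooth} shows that $N$ is not $C^\infty$ near any point of $\Sigma$ outside the intersection of the bands. This contrasts with the case of laws of positive dimension, for which $N$ is $C^\infty$ \cite[Theorem 3]{Bou12}.

We do not prove that the exceptional sets are empty. In the Bernoulli case they have Hausdorff dimension zero, but our method does not decide whether a given pair $(\lambda,p)$ is exceptional.

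The heuristic reason for these singularities is the one found by Griffiths \cite{Gri69} for diluted ferromagnets. Large regions of constant potential are rare, but they trap a particle for a long time. The difficulty is that their contribution to $N$ is tiny, and could be cancelled by that of the other configurations. We never try to isolate it at the given parameters. We show instead that an analytic continuation, if it existed for too many parameters, would spread to complex parameters and from there to a degenerate model, where it is visibly impossible.

Section \ref{section:prelim} recalls the facts we need from spectral theory and potential theory. In Section \ref{section:two} we give the sites occupied by the atom a spectral parameter $z$ and the remaining sites a second one, $w$. We then compute a scaling limit as $w\to i\infty$, where the model becomes site percolation. Section \ref{section:main} proves that a continuation in $z$ would persist up to a distance of order $1/|w|$ from the real axis. This is exactly the scale of the limit, and Theorem \ref{thm:main} follows. In Section \ref{section:weights} the complex parameters are the weights, and the degenerate model is a chain with two impurities. Section \ref{section:smooth} deals with differentiability.

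\section{Notation and preliminaries}\label{section:prelim}

\subsection{General notation}
We write $\C^\pm=\{\pm\Im z>0\}$, and $\D(z,r)$ for the open disc of center $z$ and radius $r$. The symbol $\log$ denotes the principal branch. Inner products are linear in the second variable. A function on $\C^+$ \emph{extends across} $E\in\R$ if there are a disc centered at $E$ and a holomorphic function on it which agrees with the given function on the upper half of the disc.

\subsection{The density of states}
We refer to \cite{CL90} for the following facts. The measure $dN$ defined by \eqref{eq:G} has support $\Sigma$. Almost surely, it is the weak limit of the normalized eigenvalue counting measures of the restrictions of $H$ to large cubes. Set
\[
W(z)=\int\log(E-z)\,dN(E)\qquad(z\in\C^+),
\]
so that $W'=-G$. If $d=1$, let $\gamma(E)$ be the Lyapunov exponent of the product of the random matrices $A_{V(x)}(E)$, where
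\[
A_a(E)=\begin{pmatrix}E-a&-1\\1&0\end{pmatrix}.
\]
The Thouless formula states that $\gamma(E)=\int\log|E'-E|\,dN(E')$ for $E\in\R$.

\begin{lem}\label{lem:equiv}
The function $N$ is real analytic near $E$ if and only if $G$ extends across $E$. If $d=1$, then $N$ is analytic, respectively $C^\infty$, on an open interval if and only if $\gamma$ is.
\end{lem}

\begin{proof}
The function $\Im W$ is the Poisson integral of $-\pi N$. For $d=1$, the function $\Re W$ is that of $\gamma$. If one of these boundary functions is analytic near $E$, subtract its complexification (times $i$ in the first case) from $W$. The reflection principle then shows that $W$ extends across $E$. The converse follows by taking boundary values. Finally, the distributions $\gamma'$ and $dN$ are Hilbert transforms of each other up to constant factors, and the Hilbert transform does not increase singular supports.
\end{proof}

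The set of points across which $G$ extends is open, and the poles of a meromorphic function are isolated. Hence a band is a natural boundary as soon as it contains a dense set of points across which $G$ does not extend. In that case $N$ is analytic near no point of the band.

\subsection{Plurisubharmonic functions}
We count the constant $-\infty$ among the plurisubharmonic functions. A subset of $\C^n$ is \emph{pluripolar} if it is locally contained in $\{u=-\infty\}$ for a plurisubharmonic $u\not\equiv-\infty$. A pluripolar set has Lebesgue measure zero, and so does its intersection with $\R^n$ inside $\R^n$. For $n=1$ we say \emph{polar}. Polar sets have logarithmic capacity zero and Hausdorff dimension zero. We use four standard results; see \cite{Kli91}, and \cite{Ran95} for $n=1$.
\begin{itemize}
\item[(P1)] A countable union of pluripolar sets is pluripolar.
\item[(P2)] (Cartan, Bedford--Taylor \cite{BT82}) Let $u_k$ be plurisubharmonic functions on a domain $\Omega$, locally uniformly bounded above. Let $u=\limsup_k u_k$, and let $u^*\geq u$ be its upper semicontinuous regularization. Then $u^*$ is plurisubharmonic and $\{u<u^*\}$ is pluripolar.
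\item[(P3)] (Hartogs) If moreover $u\le c$ on $\Omega$ and $c'>c$, then on each compact subset of $\Omega$ we have $u_k\le c'$ for all large $k$.
\item[(P4)] If $Z\subset\C^n$ is closed and pluripolar, then $\C^n\setminus Z$ is connected, and every plurisubharmonic function on it which is bounded above is constant.
\end{itemize}

\section{The resolvent with two spectral parameters}\label{section:two}

In this section and the next we fix $d\geq1$, a number $p\in(0,1)$ and a compactly supported probability measure $\nu$ on $\R$. We study the laws
\[
\mu_a=p\delta_a+(1-p)\nu\qquad(a\in\R).
\]

\subsection{The function $F$}
Declare each site of $\Z^d$ \emph{open} with probability $p$ and \emph{closed} otherwise, independently. Let $P$ be the orthogonal projection onto the functions supported on the open sites, and let $Q=1-P$. Let $U(x)$ be independent variables of law $\nu$, independent of $P$, and set $H_0=\Delta+UQ$. Then $H_0+aP$ is the Anderson model with law $\mu_a$.

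For $z,w\in\C^+$, the imaginary part of $H_0-zP-wQ$ is at most $-\min(\Im z,\Im w)$. We may therefore define
\[
R(z,w)=(H_0-zP-wQ)^{-1},\qquad F(z,w)=\E\inner{\delta_0}{R(z,w)\delta_0},
\]
and we have
\begin{equation}\label{eq:Rbound}
\|R(z,w)\|\le\frac1{\min(\Im z,\Im w)}.
\end{equation}
The function $F$ is holomorphic on $\C^+\times\C^+$. The averaged resolvent $G_a$ for the law $\mu_a$ satisfies
\begin{equation}\label{eq:slice}
G_a(a+z)=F(z,z+a).
\end{equation}

\subsection{The percolation limit}
As $w\to i\infty$, the closed sites become inaccessible and one is left with $P\Delta P$, the Hamiltonian of quantum percolation. It is well known that the finite open clusters give this operator a dense set of eigenvalues; see e.g.\ \cite{CCFST86}. We need to know how they are broadened when $w$ is large but finite.

For $E\in\R$, let $\Pi_E$ be the orthogonal projection onto $\{f\in\ran P: P\Delta f=Ef\}$. Set
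\[
B=Q\Delta P,\qquad \Gamma_E=\Pi_EB^*B\,\Pi_E\geq0 .
\]
Define a finite positive measure on $[0,\infty)$ by
\[
\rho_E(S)=\E\,\|1_S(\Gamma_E)\Pi_E\delta_0\|^2 .
\]

\begin{lem}\label{lem:limit}
For $E,w_0\in\R$ and $t\in\C^+$,
\[
\lim_{Y\to+\infty}\frac1Y\,F\Big(E+\frac tY,\,w_0+iY\Big)=-\int\frac{d\rho_E(x)}{t+ix}.
\]
\end{lem}

\begin{proof}
Write $R=R(E+t/Y,w_0+iY)$. All error terms below are in operator norm, with deterministic constants. On $\ran Q$ we have
\[
D_Y:=(QH_0Q-w_0-iY)^{-1}=\frac iY+O(Y^{-2}).
\]
On $\ran P$ set $A=P\Delta P-E$ and $C=t+iB^*B$. Since $A$ is self-adjoint, $\|(YA-C)^{-1}\|\le1/\Im t$. The Schur complement formula gives
\[
Y^{-1}PRP=(YA-t-YB^*D_YB)^{-1}=(YA-C)^{-1}+O(Y^{-1}).
\]
The other three blocks of $R$ are
\[
-D_YB\,PRP,\qquad -PRP\,B^*D_Y,\qquad D_Y+D_YB\,PRP\,B^*D_Y,
\]
and they are $O(1)$. Hence $Y^{-1}R=(YA-C)^{-1}P+O(Y^{-1})$.

The vectors $f_Y=(YA-C)^{-1}P\delta_0$ are bounded by $1/\Im t$. They satisfy
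\[
Af_Y=Y^{-1}(P\delta_0+Cf_Y)\to0,\qquad -\Pi_ECf_Y=\Pi_E\delta_0 .
\]
So every weak limit point $f$ lies in $\ran\Pi_E$ and solves $-(t+i\Gamma_E)f=\Pi_E\delta_0$. This determines $f$. Therefore
\[
\inner{\delta_0}{f_Y}\to-\inner{\Pi_E\delta_0}{(t+i\Gamma_E)^{-1}\Pi_E\delta_0},
\]
and we conclude by dominated convergence.
\end{proof}

\begin{lem}\label{lem:cubes}
Let $I$ be an open interval meeting $(-2d,2d)$, and let $\kappa>0$. Then there is $E\in I$ with $\rho_E([0,\kappa))>0$.
\end{lem}

\begin{proof}
For $L$ large we have $4d/(L+1)<\kappa$, and there is $\theta=\pi k/(L+1)$ with $1\le k\le L$ such that $E=2d\cos\theta\in I$. Let $\Lambda=\{1,\dots,L\}^d$ and
\[
\psi(x)=1_\Lambda(x)\prod_{j=1}^d\sin(\theta x_j).
\]
With positive probability, all sites of $\Lambda$ are open and all their neighbors outside $\Lambda$ are closed. On this event $\psi\in\ran\Pi_E$. Each of these closed sites has exactly one neighbor in $\Lambda$, and $\sum_{m=1}^L\sin^2(\theta m)=(L+1)/2$. Summing over the $2d$ faces of $\Lambda$, we get
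\[
\inner{\psi}{\Gamma_E\psi}=\|B\psi\|^2=\frac{4d\sin^2\theta}{L+1}\,\|\psi\|^2<\kappa\|\psi\|^2 .
\]

Suppose that $\rho_E([0,\kappa))=0$. By translation invariance, almost surely $1_{[0,\kappa)}(\Gamma_E)\Pi_E\delta_x=0$ for all $x\in\Z^d$. Thus $\Gamma_E\geq\kappa$ on $\ran\Pi_E$ almost surely, a contradiction.
\end{proof}

\section{Arbitrary dimension: the natural boundary for fixed weights}\label{section:main}

\subsection{Extension in two variables}

\begin{pro}\label{pro:twovar}
Let $E_0\in(-2d,2d)$ and $w_0\in\R$. No holomorphic function on a bidisc centered at $(E_0,w_0)$ agrees with $F$ on the part of the bidisc lying in $\C^+\times\C^+$.
\end{pro}

\begin{proof}
Assume that $F$ extends holomorphically to $\D(E_0,4\delta)\times\D(w_0,4\delta)$. After decreasing $\delta$, we may suppose that the extension is bounded by a constant $M\geq1/\delta$. Set
\[
I=(E_0-\delta,E_0+\delta),\qquad\kappa=\delta^2/4,
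\]
and let $E\in I$ be arbitrary. For $w\in\C^+$ expand
\begin{equation}\label{eq:taylor}
F(z,w)=\sum_{k\geq0}f_k(w)\,(z-E-i\delta)^k .
\end{equation}
Here $f_k(w)=\E\inner{\delta_0}{R(PR)^k\delta_0}$ with $R=R(E+i\delta,w)$. By \eqref{eq:Rbound},
\[
|f_k(w)|\le\delta^{-k-1}\le M\delta^{-k}\qquad(\Im w\geq\delta).
\]
Let $S$ be the segment $[w_0-\delta,w_0+\delta]+i\delta$. Since $\D(E+i\delta,2\delta)\subset\D(E_0,4\delta)$, Cauchy's inequality gives $|f_k|\le M(2\delta)^{-k}$ on $S$.

The harmonic measure of $S$ in the half-plane $\{\Im w>\delta\}$, seen from $w_0+iY$, is $\frac2\pi\arctan\frac{\delta}{Y-\delta}$. This exceeds $\delta/(2Y)$ for large $Y$. For such $Y$, the two-constants theorem yields
\[
|f_k(w_0+iY)|\le M\delta^{-k}\,2^{-k\delta/(2Y)}\qquad(k\geq0).
\]
On the disc $|z-E-i\delta|<\delta+\kappa/Y$ we have $|z-E-i\delta|\le\delta e^{\delta/(4Y)}$. There, the $k$-th term of \eqref{eq:taylor} at $w=w_0+iY$ is at most $Me^{-ck/Y}$ in modulus, where
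\[
c=\delta\Big(\frac{\log2}2-\frac14\Big)>0 .
\]
So the series converges on this disc, its sum is $O(Y)$, and it agrees with $F(\cdot,w_0+iY)$ on the part of the disc in $\C^+$. The disc contains $\D(E,\kappa/Y)$. Hence the functions
\[
t\mapsto Y^{-1}F(E+t/Y,\,w_0+iY)
\]
extend holomorphically to $\D(0,\kappa)$, with a bound independent of $Y$.

By Montel's theorem and Lemma \ref{lem:limit}, there is a holomorphic function on $\D(0,\kappa)$ which equals $\int(t+ix)^{-1}d\rho_E(x)$ for $\Im t>0$. The equality persists on the connected set $\D(0,\kappa)\setminus-i[0,\infty)$. Put $t=-iy$. Then the Stieltjes transform $\int(x-y)^{-1}d\rho_E(x)$ coincides, on both sides of $(-\kappa,\kappa)$, with a single holomorphic function. By Stieltjes inversion, $\rho_E([0,\kappa))=0$. As this holds for every $E\in I$, it contradicts Lemma \ref{lem:cubes}.
\end{proof}

\subsection{Extension along lines}
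We return to the averaged resolvent by the classical argument of Hartogs.

\begin{lem}\label{lem:lines}
Let $E_0\in(-2d,2d)$. The set of $a\in\R$ for which $z\mapsto F(z,z+a)$ extends across $E_0$ is polar.
\end{lem}

\begin{proof}
Suppose not. By (P1), there are $\delta>0$ and a non-polar set $K\subset\R$ such that $F(z,z+a)$ extends holomorphically to $\D(E_0,4\delta)$ for all $a\in K$. Let $z_0=E_0+i\delta$. For complex $a$ with $|\Im a|<\delta/2$, write
\begin{equation}\label{eq:bk}
F(z,z+a)=\sum_{k\geq0}b_k(a)(z-z_0)^k .
\end{equation}
The $b_k$ are holomorphic on this strip. By \eqref{eq:Rbound}, applied on $\D(z_0,\delta/4)$, they satisfy $|b_k|\le(4/\delta)^{k+1}$. So (P2) applies to $u=\limsup_k\frac1k\log|b_k|$.

We have $u\le-\log(3\delta)$ on $K$. Since $K$ is not polar, there is $a_0\in K$ with $u^*(a_0)\le-\log(3\delta)$. By semicontinuity, $u\le-\log(5\delta/2)$ near $a_0$. By (P3), there is $\eps>0$ such that $|b_k|\le(2\delta)^{-k}$ on $\D(a_0,\eps)$ for all large $k$.

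Thus \eqref{eq:bk} defines a holomorphic function on $\D(z_0,2\delta)\times\D(a_0,\eps)$, which is a neighborhood of $(E_0,a_0)$. It equals $F(z,z+a)$ on the subset where $\Im z>0$ and $\Im(z+a)>0$, because this subset is convex and contains $(z_0,a_0)$. This contradicts Proposition \ref{pro:twovar} with $w_0=E_0+a_0$.
\end{proof}

\subsection{The natural boundary}

\begin{thm}\label{thm:main}
Let $d\geq1$ and $p\in(0,1)$, and let $\nu$ be a compactly supported probability measure on $\R$. There is a polar set $\mathcal E\subset\R$ with the following property. For every $a\notin\mathcal E$, the band $J_a$ is a natural boundary for the averaged resolvent of the Anderson model on $\Z^d$ with law $p\delta_a+(1-p)\nu$. In particular, the integrated density of states is analytic near no point of $J_a$.
\end{thm}

\begin{proof}
Let $\mathcal E$ be the union of the sets of Lemma \ref{lem:lines} over the rational $E_0\in(-2d,2d)$. It is polar by (P1). If $a\notin\mathcal E$, then by \eqref{eq:slice} the function $G_a$ extends across none of the points $a+E_0$. These points are dense in $J_a$.
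\end{proof}

\begin{cor}\label{cor:bernoulli}
Let $d\geq1$. In each of the following cases, the whole spectrum $\Sigma$ is a natural boundary for $G$, and $N$ is analytic near no point of $\Sigma$.
\begin{enumerate}
\item $\mu=p\delta_0+(1-p)\delta_\lambda$, where $p\in(0,1)$ is arbitrary and $\lambda$ lies outside a polar set depending on $d$ and $p$.
\item $\mu=\sum_{j=0}^np_j\delta_{a_j}$, where $n\geq1$, the weights $p_j>0$ are arbitrary, and $(a_0,\dots,a_n)$ lies outside a Lebesgue null set depending on $d$ and the weights.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), Theorem \ref{thm:main} with $\nu=\delta_0$ and $a=\lambda$ covers $J_\lambda$. After translating the energy by $-\lambda$, the same theorem with $a=-\lambda$ covers $J_0$.

For (2), fix $j$. The function $G(a_j+z)$ depends continuously on $(a_0,\dots,a_n)$ for $z\in\C^+$. By Montel's theorem, the set of parameters for which it extends to a given disc with a given bound is closed. So the set where $J_{a_j}$ fails to be a natural boundary is a Borel set. Its sections in the direction of $a_j$ are polar by Theorem \ref{thm:main}, and Fubini's theorem applies.
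\end{proof}

\begin{rem}
The integral in \eqref{eq:G} defines $G$ on $\C\setminus\Sigma$, and $G(\bar z)=\overline{G(z)}$. In the cases of Corollary \ref{cor:bernoulli}, the function $G$ therefore cannot be continued across $\Sigma$ from either side. It has no second sheet.
\end{rem}

\section{Dimension one: the natural boundary for fixed coupling}\label{section:weights}

From now on $d=1$, and $a_0,\dots,a_n$ are fixed distinct real numbers, with $n\geq1$. Let
\[
\Aff=\Big\{p\in\C^{n+1}:\sum_jp_j=1\Big\}\cong\C^n .
\]
Let $\Sim\subset\Aff$ be the simplex of probability vectors, and $\Sim^\circ$ the set of those with all $p_j>0$. For $p\in\Sim$, we write $N_p$, $\gamma_p$ and $W(z,p)$ for the objects attached to the law $\sum_jp_j\delta_{a_j}$.

\subsection{The radius of meromorphy}
Let $f=\sum_kc_k(z-z_0)^k$ be a convergent power series. Let $\rad_j(f)\in(0,\infty]$ be the supremum of the $r$ such that $f$ extends meromorphically to $\D(z_0,r)$ with at most $j$ poles, counted with multiplicity. The increasing limit $\rad(f)=\lim_j\rad_j(f)$ is the \emph{radius of meromorphy} of $f$. Hadamard's theorem (\cite{Had92}, see also \cite{Sue02}) states that for $m\geq1$,
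\begin{equation}\label{eq:hadamard}
\limsup_{k\to\infty}\big|\det(c_{k+i+j})_{0\le i,j<m}\big|^{1/k}=\frac1{\rad_0(f)\cdots\rad_{m-1}(f)},
\end{equation}
where $1/\infty=0$.

The next proposition is a form of the Hartogs theorem for meromorphic functions, which goes back to Rothstein \cite{Rot50}; see also \cite{Shi89,JP11}. We prove the version we need.

\begin{pro}\label{pro:constant}
Let $Z\subset\C^n$ be closed and pluripolar, and let $\Omega=\C^n\setminus Z$. Let $f$ be holomorphic near $\{z_0\}\times\Omega$, and let $\rad(p)$ be the radius of meromorphy of $f(\cdot,p)$ at $z_0$. Suppose that $\rad\geq r_0>0$ outside a pluripolar set. Then there is $r_*\in[r_0,\infty]$ such that $\rad\geq r_*$ at every point of $\Omega$, and $\rad=r_*$ outside a pluripolar set.
\end{pro}

\begin{proof}
The Taylor coefficients $c_k(p)$ are holomorphic on $\Omega$, and locally $|c_k|\le C^{k+1}$. So (P2) applies to
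\[
u_m(p)=\limsup_{k\to\infty}\frac1{km}\log\big|\det(c_{k+i+j}(p))_{0\le i,j<m}\big|.
\]
By \eqref{eq:hadamard}, $u_m=-\frac1m\sum_{j<m}\log\rad_j$. Hence $u_m$ decreases to $-\log\rad$, and $u_m^*$ decreases to a plurisubharmonic function $u$. We have $u\geq-\log\rad$ everywhere, with equality outside a pluripolar set by (P1) and (P2). Thus $u\le-\log r_0$ almost everywhere, and then everywhere by the submean inequality. By (P4), $u$ is constant, and we take $r_*=e^{-u}$.
\end{proof}

\subsection{Meromorphic extension to complex weights}
We use the fact that transfer operators of analytic contractions are compact; for its role in the theory of Lyapunov exponents see \cite{Rue79,Pol10}. Let
\[
\mathsf U=\{\xi\in\C:|\xi|<8,\ \Im\xi>-\tfrac14\},\qquad \mathsf K=\{\xi\in\C:|\xi|\le4,\ \Im\xi\geq0\}.
\]
Suppose that $\Im z>\frac12$. For $\xi\in\mathsf U$ and $a\in\R$ we have $\Im(a-z-\xi)<-\frac14$. Hence
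\[
\phi_a(\xi)=\frac1{a-z-\xi}
\]
maps $\mathsf U$ into its compact subset $\mathsf K$. On the Banach space $H^\infty(\mathsf U)$ define, for $p\in\Aff$,
\[
T_{z,p}f=\sum_jp_j\,f\circ\phi_{a_j},\qquad S_{z,p}f=f-T_{z,p}f+f(0),
\]
and let $\ell_{z,p}\in H^\infty(\mathsf U)$ be the function $\sum_jp_j\log(a_j-z-\xi)$. By Cauchy's inequalities, these objects are holomorphic in $(z,p)$ for the norm topology. By Montel's theorem, $1-S_{z,p}$ is compact.

For $p\in\Sim$, the Markov chain on the compact set $\mathsf K$ with transition operator $T_{z,p}$ has a stationary probability measure. We choose one and call it $\sigma_{z,p}$.

\begin{lem}\label{lem:transfer}
If $\Im z>\frac12$ and $p\in\Sim$, then $S_{z,p}$ is invertible and
\begin{equation}\label{eq:W}
W(z,p)=(S_{z,p}^{-1}\ell_{z,p})(0)=\int\ell_{z,p}\,d\sigma_{z,p}.
\end{equation}
\end{lem}

\begin{proof}
We drop the indices. Stationarity gives $\int Sf\,d\sigma=f(0)$. If $Sf=0$, then $f(0)=0$ and $f=Tf$, so $\sup_{\mathsf U}|f|\le\max_{\mathsf K}|f|$. By the maximum principle $f$ is constant, hence zero. The Fredholm alternative shows that $S$ is invertible, and the second equality in \eqref{eq:W} follows.

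Let $f=S^{-1}\ell$. Then $\sum_{k<m}T^k\ell=mf(0)+f-T^mf$, so
\[
f(0)=\lim_{m\to\infty}\frac1m\,\E\sum_{k=1}^m\log\big(V(k)-z-\xi_{k-1}\big),
\]
where $\xi_0=0$ and $\xi_k=\phi_{V(k)}(\xi_{k-1})$. Let $D_k$ be the determinant of the restriction of $H-z$ to $\{1,\dots,k\}$. The three-term recursion for $D_k$ gives $D_k/D_{k-1}=V(k)-z-\xi_{k-1}$. So the sum above is a holomorphic logarithm of $D_m$. The same is true of $\sum_i\log(E_i-z)$, where the $E_i$ are the eigenvalues of the restriction of $H$ to $\{1,\dots,m\}$. Both are $m\log(-z)+o(1)$ as $z\to i\infty$, so they coincide. Letting $m\to\infty$ gives $f(0)=W(z,p)$.
\end{proof}

We define $W(z,p)$ by the first equality of \eqref{eq:W} whenever $S_{z,p}$ is invertible. Fix $E_0\in\R$ and set
\[
z_0=E_0+i,\qquad Z=\{p\in\Aff:S_{z_0,p}\text{ is not invertible}\}.
\]
The usual reduction to finite rank shows that $Z$ is locally the zero set of a holomorphic determinant. It does not meet $\Sim$, so it is a proper analytic subset of $\Aff$, closed and pluripolar. The function $W$ is holomorphic near $\{z_0\}\times(\Aff\setminus Z)$. For $p\notin Z$, the analytic Fredholm theorem shows that $W(\cdot,p)$ is meromorphic on $\{\Im z>\frac12\}$. Thus Proposition \ref{pro:constant} applies to $W$ with $r_0=\frac12$.

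\subsection{The dilute limit}
Let $a$ and $b$ be two different values among the $a_j$, and let $\lambda=b-a$. For $s\in\C$, let $p(s)\in\Aff$ give the weight $1-s$ to $a$ and the weight $s$ to $b$. We compute the first terms of Lifshitz's expansion in the concentration $s$; cf.\ \cite{Lif65}.

For $z\in\C^+$, let $\zeta=\zeta(z)$ be the root of $\zeta+\zeta^{-1}=a-z$ with $|\zeta|<1$. It lies in $\C^+$ and is fixed by $\phi_a$. If $\Im z>\frac12$, it lies in $\mathsf K$. For $\Im\xi\geq0$ set
\[
\psi(\xi)=\log(b-z-\zeta-\xi)-\log(a-z-\zeta-\xi).
\]
Both arguments are in $\C^-$. Define also
\[
X(\xi)=\frac{\xi-\zeta}{\zeta^{-1}-\xi},\qquad \beta=\frac{\lambda}{\lambda+\zeta^{-1}-\zeta}.
\]
A direct computation, using $\phi_b(\xi)=\phi_a(\xi-\lambda)$, gives
\begin{equation}\label{eq:identities}
X\circ\phi_a=\zeta^2X,\qquad X(\phi_b(\zeta))=-\zeta^2\beta,\qquad e^{\psi(\xi)-\psi(\zeta)}=1+\beta X(\xi).
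\end{equation}
The first identity shows that the iterates $\phi_a^m$ converge to $\zeta$ exponentially fast. So
\[
W_0=\log\zeta^{-1},\qquad W_1=\psi(\zeta),\qquad W_2=\sum_{m\geq0}\big[\psi(\phi_a^m\phi_b(\zeta))-\psi(\zeta)\big]
\]
are holomorphic functions of $z\in\C^+$.

\begin{lem}\label{lem:dilute}
For $\Im z>\frac12$, the Taylor series of $W(z,p(s))$ at $s=0$ begins with $W_0+sW_1+s^2W_2$.
\end{lem}

\begin{proof}
The function is holomorphic near $s=0$, so it suffices to let $s\downarrow0$. Write $\sigma_s=\sigma_{z,p(s)}$. For $c\in\{a,b\}$ and $\xi\in\mathsf K$,
\[
\log(c-z-\xi)+\log\big(\zeta^{-1}-\phi_c(\xi)\big)=\log\zeta^{-1}+\log(c-z-\zeta-\xi).
\]
Indeed, the two sides have the same exponential, and their imaginary parts lie in $(-2\pi,0)$. Average over $c$ with the weights $p(s)$ and over $\xi$ with respect to $\sigma_s$. Since $a-z-\zeta=\zeta^{-1}$, stationarity and \eqref{eq:W} give
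\[
W(z,p(s))=W_0+s\int\psi\,d\sigma_s .
\]

The function $g=\sum_{m\geq0}(\psi\circ\phi_a^m-\psi(\zeta))$ is continuous on $\mathsf K$. It satisfies $g(\zeta)=0$ and $g-g\circ\phi_a=\psi-\psi(\zeta)$. By stationarity again,
\[
\int\psi\,d\sigma_s=W_1+s\int(g\circ\phi_b-g\circ\phi_a)\,d\sigma_s .
\]
Every weak limit point of $\sigma_s$ as $s\downarrow0$ is invariant under $\phi_a$, and therefore equals $\delta_\zeta$. So the last integral tends to $g(\phi_b(\zeta))=W_2$.
\end{proof}

\begin{lem}\label{lem:lambert}
Let $E_0$ be an interior point of $J_a$. Then $W_0$ and $W_1$ extend across $E_0$, whereas $W_2$ has no meromorphic extension to a neighborhood of $E_0$.
\end{lem}

\begin{proof}
The function $\zeta$ extends conformally to a neighborhood of $E_0$. For real $z$ it equals $e^{i\theta}$ with $0<\theta<\pi$. The numbers $\zeta^{-1}$, $a-z-2\zeta=-2i\sin\theta$ and $b-z-2\zeta=\lambda-2i\sin\theta$ are then still in $\C^-$. Hence $W_0$ and $W_1$ extend across $E_0$.

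Moreover, $|\beta(E_0)|^2=\lambda^2/(\lambda^2+4\sin^2\theta)$. So $0<|\beta|\le\beta_0<1$ on a small disc centered at $E_0$. By \eqref{eq:identities}, on the upper half of this disc $W_2$ differs by a constant from
\[
\sum_{m\geq1}\log(1-\beta^2\zeta^{2m})=-\sum_{k\geq1}\frac{\beta^{2k}}k\,\frac{\zeta^{2k}}{1-\zeta^{2k}}.
\]
Let $E_1$ be a real point of the disc such that $\zeta(E_1)^2$ is a root of unity, of order $q$ say. Let $z$ tend to $E_1$ along the curve $\zeta=\zeta(E_1)e^{-\tau}$, $\tau\downarrow0$. Then $\tau\zeta^{2k}/(1-\zeta^{2k})$ is bounded by $1/(2k)$ in modulus. It tends to $1/(2k)$ if $q$ divides $k$, and to $0$ otherwise. By dominated convergence,
\[
\lim_{\tau\downarrow0}\tau W_2=-\frac1{2q^2}\sum_{j\geq1}\frac{y^j}{j^2},\qquad y=\beta(E_1)^{2q}.
\]
The last sum has modulus at least $(2-\pi^2/6)|y|>0$. So $W_2$ is unbounded near every such $E_1$, and these points are dense in a real neighborhood of $E_0$.
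\end{proof}

\subsection{The natural boundary}

\begin{thm}\label{thm:weights}
Let $d=1$ and $n\geq1$, and let $a_0,\dots,a_n$ be any distinct real numbers. For all $p\in\Sim^\circ$ outside a pluripolar set, $\Sigma=\bigcup_jJ_{a_j}$ is a natural boundary for the averaged resolvent of the Anderson model with law $\sum_jp_j\delta_{a_j}$. Neither $N_p$ nor $\gamma_p$ is then analytic near any point of $\Sigma$.
\end{thm}

\begin{proof}
Let $a$ be one of the $a_j$, let $b$ be another one, and let $E_0$ be an interior point of $J_a$. Let $r_*$ be the constant which Proposition \ref{pro:constant} attaches to $W$ at $z_0=E_0+i$. We claim that $r_*\le1$.

Suppose that $r_*>1$. The closed disc of radius $1$ centered at $z_0$ meets $\R$ only at $E_0$. By Lemma \ref{lem:lambert}, there is $r\in(1,r_*)$ such that $W_0$ and $W_1$ are holomorphic on $\D(z_0,r)$. The set $Z'=\{s\in\C:p(s)\in Z\}$ is analytic and does not contain $0$, so it is closed and discrete. By Lemma \ref{lem:dilute},
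\[
f(z,s)=\frac{W(z,p(s))-W_0(z)-sW_1(z)}{s^2}
\]
is holomorphic near $\{z_0\}\times(\C\setminus Z')$, and $f(\cdot,0)=W_2$. For $s\neq0$, the radius of meromorphy of $f(\cdot,s)$ is at least $r$, because that of $W(\cdot,p)$ is at least $r_*$ for \emph{every} $p\notin Z$. By Proposition \ref{pro:constant}, applied now to $f$, the same bound holds at $s=0$. This contradicts Lemma \ref{lem:lambert} and proves the claim.

So the radius of meromorphy of $W(\cdot,p)$ at $z_0$ is at most $1$ outside a pluripolar set. On the other hand, it exceeds $1$ if $p\in\Sim$ and $W(\cdot,p)$ extends across $E_0$. Let $a$ run through the $a_j$ and $E_0$ through the rational interior points of $J_a$. The theorem follows from (P1) and Lemma \ref{lem:equiv}.
\end{proof}

\section{Dimension one: failure of infinite differentiability}\label{section:smooth}

We keep the notation of Section \ref{section:weights}. Throughout this section, $I$ is a bounded open interval.

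\subsection{A dichotomy in the weights}
Peres \cite{Per91} proved that the Lyapunov exponent is analytic in the weights. We repeat his argument in order to have uniformity in the energy.

\begin{lem}\label{lem:peres}
There are a domain $\Omega\subset\Aff$ containing $\Sim^\circ$ and a continuous function $\gamma(E,p)$ on $\overline I\times\Omega$, holomorphic in $p$, which equals $\gamma_p(E)$ for $p\in\Sim^\circ$.
\end{lem}

\begin{proof}
For a word $\omega=(j_1,\dots,j_m)$, write $p^\omega=p_{j_1}\cdots p_{j_m}$ and $A_\omega=A_{a_{j_m}}(E)\cdots A_{a_{j_1}}(E)$. Fix a point of $\overline I\times\Sim^\circ$. The matrices $A_{a_0}A_{a_1}^{-1}$ and $A_{a_1}^{-1}A_{a_0}$ are nontrivial unipotents with different fixed lines. So the group generated by the $A_{a_j}$ is noncompact and preserves no finite union of lines. Under these hypotheses, Furstenberg's theorem \cite[Part A, Chapters II and III]{BL85} states that $\gamma_p(E)>0$ and that
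\[
\frac1m\sum_{|\omega|=m}p^\omega\log|A_\omega v|\to\gamma_p(E)
\]
uniformly over unit vectors $v\in\R^2$. Choose $m$ so that the sum is at least $1$ for all $v$. A first order expansion in $\alpha$ gives $\alpha,\vartheta\in(0,1)$ with
\begin{equation}\label{eq:contraction}
\sup_{|v|=1}\sum_{|\omega|=m}|p^\omega|\,|A_\omega v|^{-2\alpha}<\vartheta .
\end{equation}
This inequality persists on a neighborhood of our point in $\overline I\times\Aff$.

Equip the projective line with the distance $|\det(v,v')|$, where $v,v'$ are unit vectors, and let $[\,\cdot\,]$ be the $\alpha$-H\"older seminorm. A matrix $A\in\mathrm{SL}(2,\R)$ divides this distance by $|Av|\,|Av'|$. Let $Lf=\sum_jp_j\,f\circ A_{a_j}$, acting on functions on the projective line. By \eqref{eq:contraction} and the Cauchy--Schwarz inequality, $[L^mf]\le\vartheta[f]$. We also have $[Lf]\le C[f]$ and, since $L1=1$, $\|Lf-f\|_\infty\le C[f]$.

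Take $f(v)=\sum_jp_j\log|A_{a_j}v|$. Then $L^kf$ converges to a constant $\gamma(E,p)$, uniformly for $(E,p)$ near our point. The limit is continuous, and holomorphic in $p$. For $p\in\Sim^\circ$, the Ces\`aro means of $L^kf$ tend to $\gamma_p(E)$, so $\gamma(E,p)=\gamma_p(E)$. By compactness of $\overline I$, each point of $\Sim^\circ$ is the center of a ball of $\Aff$ on which the convergence is uniform for all $E\in\overline I$. Let $\Omega$ be the union of these balls.
\end{proof}

\begin{pro}\label{pro:dichotomy}
The set $K=\{p\in\Sim^\circ:N_p\in C^\infty(I)\}$ is either pluripolar or equal to $\Sim^\circ$.
\end{pro}

\begin{proof}
Suppose that $K$ is not pluripolar. For a real function $\chi\in C_c^\infty(I)$, the Fourier coefficients
\[
c_k(p)=\int_I\chi(E)\,\gamma(E,p)\,e^{-2\pi ikE/|I|}\,dE
\]
are holomorphic and locally uniformly bounded on $\Omega$. So (P2) applies to
\[
u=\limsup_{k\to+\infty}\frac{\log|c_k|}{\log k}.
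\]
For $p\in\Sim^\circ$ we have $c_{-k}=\overline{c_k}$, so $u(p)=-\infty$ exactly when $\chi\gamma_p$ is smooth. By Lemma \ref{lem:equiv}, $u=-\infty$ on $K$. Hence $u^*=-\infty$ on a set which is not pluripolar, and therefore on all of $\Omega$. Thus $\chi\gamma_p$ is smooth for every $p\in\Sim^\circ$. Since $\chi$ is arbitrary, Lemma \ref{lem:equiv} gives $K=\Sim^\circ$.
\end{proof}

\subsection{Energies outside one of the bands}
The second alternative is excluded by Halperin's argument \cite{Hal67,ST85}, which we localize in energy.

\begin{lem}\label{lem:halperin}
Suppose that $\overline I\subset J_{a_k}\setminus J_{a_j}$ for some $j$ and $k$. If $p\in\Sim^\circ$ and $p_j$ is close enough to $1$, then $N_p$ is not locally Lipschitz on $I$.
\end{lem}

\begin{proof}
Let $V_m$ equal $a_k$ on $\{1,\dots,m\}$ and $a_j$ elsewhere. The essential spectrum of $\Delta+V_m$ is $J_{a_j}$. At the midpoint of $I$, the operator $\Delta+a_k$ has finitely supported approximate eigenvectors. So for some large $m$, the operator $\Delta+V_m$ has spectrum in $I$, that is, an eigenvalue $E_*\in I$. The corresponding eigenvector is $O(e^{-\kappa|x|})$ for some $\kappa>0$.

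Let $\psi_L$ be its truncation to $[-L,L]$, with $L$ large. If $V=V_m$ on the window $[-L-1,L+1]$, then $\psi_L$ and $(H-E_*)\psi_L$ are supported in this window, and
\[
\|(H-E_*)\psi_L\|\le\eps_L\|\psi_L\|,\qquad\eps_L=Ce^{-\kappa L}.
\]
Cut a long interval of $\Z$ into windows of length $2L+3$. Each of them carries a translate of this pattern with probability at least $p_k^mp_j^{2L+3}$. The translates of $\psi_L$ in these windows span a subspace on which $\|(H-E_*)f\|\le\eps_L\|f\|$. So the restriction of $H$ to the long interval has at least as many eigenvalues in $[E_*-\eps_L,E_*+\eps_L]$ as there are such windows. By the law of large numbers,
\[
dN_p\big([E_*-\eps_L,E_*+\eps_L]\big)\geq\frac{p_k^m\,p_j^{2L+3}}{2L+3}.
\]
If $p_j^2>e^{-\kappa}$, the right-hand side is not $O(\eps_L)$ as $L\to\infty$.
\end{proof}

\begin{thm}\label{thm:smooth}
Let $d=1$ and $n\geq1$, and let $a_0,\dots,a_n$ be any distinct real numbers. For all $p\in\Sim^\circ$ outside a pluripolar set, neither $N_p$ nor $\gamma_p$ is $C^\infty$ near any point of the nonempty set $\Sigma\setminus\bigcap_jJ_{a_j}$.
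\end{thm}

\begin{proof}
Every neighborhood of such a point contains an interval $I$ with rational endpoints which satisfies the hypothesis of Lemma \ref{lem:halperin}. For this $I$, the set $K$ of Proposition \ref{pro:dichotomy} is different from $\Sim^\circ$, so it is pluripolar. We conclude by (P1) and Lemma \ref{lem:equiv}.
\end{proof}

\begin{rem}
Consider the Anderson--Bernoulli model on $\Z$ with $\lambda\neq0$ and $0<p<1$. By Corollary \ref{cor:bernoulli} and Theorem \ref{thm:weights}, the set of pairs $(\lambda,p)$ for which $\Sigma$ is not a natural boundary meets every horizontal line and every vertical line in a polar set. We expect it to be empty. On the overlap $J_0\cap J_\lambda$ of the two bands, our results exclude analyticity but leave open whether $N$ can be $C^\infty$.
\end{rem}

\begin{thebibliography}{CCFST86}

\bibitem[BT82]{BT82} E. Bedford and B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. \textbf{149} (1982), 1--40.

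\bibitem[BL85]{BL85} P. Bougerol and J. Lacroix, \emph{Products of Random Matrices with Applications to Schr\"odinger Operators}, Birkh\"auser, 1985.

\bibitem[Bou12]{Bou12} J. Bourgain, \emph{On the Furstenberg measure and density of states for the Anderson--Bernoulli model at small disorder}, J. Anal. Math. \textbf{117} (2012), 273--295.

\bibitem[Bou14]{Bou14} J. Bourgain, \emph{An application of group expansion to the Anderson--Bernoulli model}, Geom. Funct. Anal. \textbf{24} (2014), 49--62.

\bibitem[CK86]{CK86} M. Campanino and A. Klein, \emph{A supersymmetric transfer matrix and differentiability of the density of states in the one-dimensional Anderson model}, Comm. Math. Phys. \textbf{104} (1986), 227--241.

\bibitem[CKM87]{CKM87} R. Carmona, A. Klein and F. Martinelli, \emph{Anderson localization for Bernoulli and other singular potentials}, Comm. Math. Phys. \textbf{108} (1987), 41--66.

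\bibitem[CL90]{CL90} R. Carmona and J. Lacroix, \emph{Spectral Theory of Random Schr\"odinger Operators}, Birkh\"auser, 1990.

\bibitem[CCFST86]{CCFST86} J. T. Chayes, L. Chayes, J. R. Franz, J. P. Sethna and S. A. Trugman, \emph{On the density of states for the quantum percolation problem}, J. Phys. A \textbf{19} (1986), L1173--L1177.

\bibitem[CFS84]{CFS84} F. Constantinescu, J. Fr\"ohlich and T. Spencer, \emph{Analyticity of the density of states and replica method for random Schr\"odinger operators on a lattice}, J. Stat. Phys. \textbf{34} (1984), 571--596.

\bibitem[DG84]{DG84} B. Derrida and E. Gardner, \emph{Lyapounov exponent of the one dimensional Anderson model: weak disorder expansions}, J. Physique \textbf{45} (1984), 1283--1295.

\bibitem[Gri69]{Gri69} R. B. Griffiths, \emph{Nonanalytic behavior above the critical point in a random Ising ferromagnet}, Phys. Rev. Lett. \textbf{23} (1969), 17--19.

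\bibitem[Had92]{Had92} J. Hadamard, \emph{Essai sur l'\'etude des fonctions donn\'ees par leur d\'eveloppement de Taylor}, J. Math. Pures Appl. (4) \textbf{8} (1892), 101--186.

\bibitem[Hal67]{Hal67} B. I. Halperin, \emph{Properties of a particle in a one-dimensional random potential}, Adv. Chem. Phys. \textbf{13} (1967), 123--177.

\bibitem[HV17]{HV17} E. Hart and B. Vir\'ag, \emph{H\"older continuity of the integrated density of states in the one-dimensional Anderson model}, Comm. Math. Phys. \textbf{355} (2017), 839--863.

\bibitem[JP11]{JP11} M. Jarnicki and P. Pflug, \emph{Separately Analytic Functions}, European Mathematical Society, 2011.

\bibitem[KW81]{KW81} M. Kappus and F. Wegner, \emph{Anomaly in the band centre of the one-dimensional Anderson model}, Z. Phys. B \textbf{45} (1981), 15--21.

\bibitem[Kli91]{Kli91} M. Klimek, \emph{Pluripotential Theory}, Oxford University Press, 1991.

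\bibitem[KS80]{KS80} H. Kunz and B. Souillard, \emph{Sur le spectre des op\'erateurs aux diff\'erences finies al\'eatoires}, Comm. Math. Phys. \textbf{78} (1980), 201--246.

\bibitem[Lif65]{Lif65} I. M. Lifshitz, \emph{Energy spectrum structure and quantum states of disordered condensed systems}, Soviet Phys. Uspekhi \textbf{7} (1965), 549--573.

\bibitem[Llo69]{Llo69} P. Lloyd, \emph{Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian: non-existence of localized states}, J. Phys. C \textbf{2} (1969), 1717--1725.

\bibitem[MM87]{MM87} F. Martinelli and L. Micheli, \emph{On the large-coupling-constant behavior of the Liapunov exponent in a binary alloy}, J. Stat. Phys. \textbf{48} (1987), 1--18.

\bibitem[Per91]{Per91} Y. Peres, \emph{Analytic dependence of Lyapunov exponents on transition probabilities}, in: Lyapunov Exponents (Oberwolfach, 1990), Lecture Notes in Math. 1486, Springer, 1991, 64--80.

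\bibitem[Pol10]{Pol10} M. Pollicott, \emph{Maximal Lyapunov exponents for random matrix products}, Invent. Math. \textbf{181} (2010), 209--226.

\bibitem[Ran95]{Ran95} T. Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.

\bibitem[Rot50]{Rot50} W. Rothstein, \emph{Ein neuer Beweis des Hartogsschen Hauptsatzes und seine Ausdehnung auf meromorphe Funktionen}, Math. Z. \textbf{53} (1950), 84--95.

\bibitem[Rue79]{Rue79} D. Ruelle, \emph{Analycity properties of the characteristic exponents of random matrix products}, Adv. Math. \textbf{32} (1979), 68--80.

\bibitem[Shi89]{Shi89} B. Shiffman, \emph{Separate analyticity and Hartogs theorems}, Indiana Univ. Math. J. \textbf{38} (1989), 943--957.

\bibitem[ST85]{ST85} B. Simon and M. Taylor, \emph{Harmonic analysis on $SL(2,\R)$ and smoothness of the density of states in the one-dimensional Anderson model}, Comm. Math. Phys. \textbf{101} (1985), 1--19.

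\bibitem[Sue02]{Sue02} S. P. Suetin, \emph{Pad\'e approximants and efficient analytic continuation of a power series}, Russian Math. Surveys \textbf{57} (2002), 43--141.

\end{thebibliography}

\end{document}
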